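\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Arn}{Arn}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\gen}{gen}

\title{Arnold Conjecture and torsion in quantum homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a lower bound for the number of periodic orbits of a non-degenerate Hamiltonian on any closed symplectic manifold, which records how the quantum product acts on the torsion of integral homology. It implies the bounds of Abouzaid--Blumberg and of Bai--Xu, and it exceeds both on a simply connected projective manifold, where it is attained. We also prove that it is attained on every simply connected manifold of dimension at least six whose group of periods is not discrete; in that case it agrees with the bound of Bai and Xu. When $b_2\geq 3$, this determines the minimal number of orbits on such a manifold for an open and dense set of symplectic forms. The Hamiltonians which attain the bound are obtained by merging degenerate fixed points that carry torsion in different degrees.
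\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We begin with the results and their relation to earlier work. We then deduce the two general theorems from five propositions, which are proved in the body of the paper.

\subsection{The main results}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. We write $\Arn(M,\omega)$ for the least number of contractible $1$-periodic orbits of a non-degenerate Hamiltonian $H\colon S^1\times M\to\bR$. Homology has integer coefficients unless otherwise indicated. Let $b(M)$ be the sum of the Betti numbers, let $N\geq0$ generate $c_1(\pi_2M)$, and let $\gen(G)$ be the least number of generators of a finite abelian group $G$.

Following Floer \cite{Fl}, Fukaya--Ono \cite{FO} and Liu--Tian \cite{LT} proved that $\Arn(M,\omega)\geq b(M)$. Abouzaid and Blumberg \cite{AB} used Morava $K$-theory to replace $b(M)$ by $\dim H_*(M;\bF_p)$, for any prime $p$. The best known bound in terms of $H_*(M)$ is due to Bai and Xu \cite{BX1} (see also Rezchikov \cite{Re}):
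\begin{equation}\label{eq:BX}
\Arn(M,\omega)\geq b(M)+2\tau,\qquad
\tau=\sum_{j\in\bZ/2N}\gen\Big(\bigoplus_{i\equiv j}\Tors H_i(M)\Big).
\end{equation}
This bound allows torsion classes of coprime orders to share a pair of orbits whenever their degrees agree modulo $2N$. We shall see that the quantum product can prevent such sharing, and that for generic forms on simply connected manifolds nothing does.

Let $\Pi=\pi_2M/(\ker\omega\cap\ker c_1)$, and let $\Lambda$ be the graded Novikov ring. Its homogeneous elements are series $\lambda=\sum_{A\in\Pi}n_Aq^A$ with integer coefficients and finitely many terms below any given area, and $\deg q^A=-2c_1(A)$. Let $\nu(\lambda)$ be the least area of a term of $\lambda$, with $\nu(0)=+\infty$. The module $QH_*=H_*(M)\otimes\Lambda$ carries an integral quantum product $*$, recalled in Section \ref{sec:floer}, which preserves the submodule
\[
T=\Tors H_*(M)\otimes\Lambda .
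\]

\begin{defin}
An \emph{admissible system} consists of homogeneous generators $x_1,\dots,x_k$ of the $\Lambda$-module $T$ and weights $w_1,\dots,w_k\in\bR$ such that, for each $i$ and each homogeneous $\alpha\in H_*(M)$, there is an expression
\[
\alpha*x_i=\sum_l\lambda_lx_l,\qquad w_l-\nu(\lambda_l)\leq w_i\ \text{ for all } l .
\]
We write $\ell=\ell(M,\omega)$ for the least possible value of $k$.
\end{defin}

\begin{thm}\label{thm:lower}
Every closed symplectic manifold satisfies
\[
\Arn(M,\omega)\geq b(M)+2\ell\geq b(M)+2\tau .
\]
\end{thm}

The \emph{group of periods} is $\cP=\{(\omega(A),-c_1(A))\mid A\in\pi_2M\}\subset\bR\times\bZ$. It fails to be discrete exactly when the areas of spheres of Chern number zero are dense in $\bR$.

\begin{thm}\label{thm:sharp}
If $M$ is simply connected, $2n\geq6$, and $\cP$ is not discrete, then
\[
\Arn(M,\omega)=b(M)+2\ell=b(M)+2\tau .
\]
\end{thm}

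\begin{cor}
If $M$ is simply connected, $2n\geq6$ and $b_2(M)\geq3$, then $\Arn(M,\omega)=b(M)+2\tau$ for an open and dense set of symplectic forms.
\end{cor}

\begin{proof}
The kernel of $c_1$ has rank at least two, so the forms for which $\cP$ is not discrete are dense. A non-degenerate Hamiltonian keeps its number of orbits under a small change of $\omega$, and $\tau$ is locally constant. Openness therefore follows from \eqref{eq:BX}.
\end{proof}

The hypothesis on $\cP$ cannot be removed from the formula $\Arn=b+2\tau$, because Theorem \ref{thm:lower} is strictly stronger than \eqref{eq:BX}:

\begin{thm}\label{thm:example}
There is a simply connected projective manifold $X$ of real dimension $10$, with a K\"ahler form $\omega$, for which $\tau=4$, $\ell=6$, and
\[
\Arn(X,\omega)=b(X)+12 .
\]
There are K\"ahler forms $\omega'$ arbitrarily close to $\omega$ with $\Arn(X,\omega')=b(X)+8$.
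\end{thm}

\begin{rem}
Arnold's prediction that $\Arn(M,\omega)$ is at least the minimal number of critical points of a Morse function was disproved in dimension $12$ in \cite{O1}, and for simply connected manifolds in dimension $22$ in \cite{O2}. The paper \cite{O3} gives an example, of dimension $3332$, on which \eqref{eq:BX} is attained and is smaller than the Morse number. Theorem \ref{thm:sharp} shows that attaining \eqref{eq:BX} is the generic behaviour. It also gives simply connected counterexamples in dimension $8$ (Remark \ref{rem:eight}). When $N=1$, Poincar\'e duality gives $b(M)+2\tau=\max_p\dim H_*(M;\bF_p)$, so that under the hypotheses of Theorem \ref{thm:sharp} the bound of \cite{AB} is then optimal.
\end{rem}

\begin{rem}
The work closest to Theorem \ref{thm:sharp} is that of Jiao and Yuan \cite{JY}. They allow degenerate fixed points, and show under a small-period hypothesis that the minimum is then one or two. Like them, we use small periods to match actions and join fixed points along arcs which span discs of zero area; see also \cite{BHS,Ji}. In the non-degenerate problem one must in addition control the germ of the merged point, so that it can be resolved with few orbits. Merging critical points of functions goes back to Takens \cite{Ta}. The obstruction in Theorem \ref{thm:example} uses negative monotonicity in the way that the cup-length estimate of L\^e and Ono \cite{LO} does.
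\end{rem}

\begin{rem}
We do not know whether $\Arn=b+2\ell$ for every simply connected manifold with discrete periods, and our construction does not apply in dimension four. The number $\ell$ ignores the further orbits which a fundamental group can force \cite{OP}.
\end{rem}

\subsection{Reduction to the main constructions}

\subsubsection{Filtered Floer complexes}

Let $H$ be non-degenerate. A chain $\xi$ in the Floer complex $CF_*(H)$ is a series of capped contractible orbits, and we write $\cA(\xi)$ for the largest action which occurs in it, with $\cA(0)=-\infty$. Thus $\cA(\lambda\xi)=\cA(\xi)-\nu(\lambda)$. The degree zero part $\Lambda_0$ of $\Lambda$ is an integral domain. The group $CF_j(H)$ is a free $\Lambda_0$-module, with one generator for each contractible orbit whose degree is $j$ modulo $2N$.

\begin{prop}\label{prop:floer}
There is an isomorphism $QH_*\cong HF_*(H)$ of graded $\Lambda$-modules. If $c(x)$ denotes the infimum of the actions of the cycles representing a homogeneous class $x$, then $c(\alpha*x)\leq c(x)$ for all homogeneous $\alpha\in H_*(M)$.
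\end{prop}

\begin{prop}\label{prop:basis}
Let $P\subset CF_j(H)$ be a $\Lambda_0$-submodule.
\begin{enumerate}
\item There are $\xi_1,\dots,\xi_k\in P$, with $k\leq\operatorname{rank}P$, such that each $\xi\in P$ can be written as $\sum\lambda_i\xi_i$ with $\cA(\lambda_i\xi_i)\leq\cA(\xi)$ for all $i$.
\item Each coset of $P$ contains an element of least action.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $j$ run through a set of representatives of $\bZ/2N$. Let $B_j\subset CF_j(H)$ be the module of boundaries, and $r_j$ its rank. Counting dimensions over the fraction field of $\Lambda_0$, we find that $H$ has exactly $b(M)+2\sum r_j$ contractible orbits.

Let $S_j$ be the module of chains which have a non-zero integer multiple in $B_j$. It consists of cycles, it has rank $r_j$, and $S_j/B_j=T_j$. Applying Proposition \ref{prop:basis}(1) to each $S_j$ gives at most $\sum r_j$ cycles $\xi_i$, whose classes $x_i$ generate $T$. Put $w_i=\cA(\xi_i)$. For $\alpha\in H_*(M)$, the class $\alpha*x_i$ is torsion and $c(\alpha*x_i)\leq w_i$. By Proposition \ref{prop:basis}(2), applied to the boundaries, this class is represented by a cycle of action at most $w_i$. That cycle lies in $q^AS_j$ for some $A$ and $j$, and expanding it by Proposition \ref{prop:basis}(1) shows that the system $(x_i,w_i)$ is admissible. Hence $\ell\leq\sum r_j$.

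Finally, for each prime $p$, the quotient $T_j/pT_j$ is a vector space over the field $\Lambda_0/p\Lambda_0$, of dimension the $p$-rank of $\bigoplus_{i\equiv j}\Tors H_i(M)$. A homogeneous generating set has at least this many elements of degree $j$ modulo $2N$. Choosing the best prime for each $j$ gives $\ell\geq\tau$.
\end{proof}

\subsubsection{Conical fixed points}

Write points of $\bR^d$ as $w=(s,\sigma,x,y,\dots)$. When $d=2n$, these are Darboux coordinates in which $(s,\sigma)$ and $(x,y)$ are conjugate pairs, and the flow of a Hamiltonian $F$ satisfies $\dot x=\partial_yF$. We denote this flow by $\phi_F^t$, and put $\phi_F=\phi^1_F$.

A \emph{cone} is a function
\[
C_h(w)=|w|\,e^{-1/|w|^2}\,h(w/|w|),
\]
where $h\colon S^{d-1}\to\bR$ is smooth, has $0$ as a regular value, and equals a positive multiple of $y$ on the hemisphere $s\geq0$. A cone is smooth, it is flat at the origin, and it has no other critical point. Its \emph{links} are $L_\pm=\{\pm h\geq0\}$, and its \emph{local homology} is $H_*(D^d,L_-)$.

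From now on, a Hamiltonian diffeomorphism $\phi$ comes with an isotopy $\phi_t$, generated by $H_t$. A point $p$ is a \emph{conical fixed point} if $\phi_t(p)=p$ for all $t$, and $\phi=\phi_{C_h}$ near $p$ in some Darboux chart centred at $p$. Then $d\phi_t(p)$ is a loop of symplectic matrices, and we define the \emph{label} of $p$ to be
\[
\Big(\int_0^1H_t(p)\,dt,\ \text{the Maslov index of }d\phi_t(p)\Big)\in\bR\times\bZ .
\]
The Maslov index is normalised so that the flow of $\pi|z|^2$ on $\bC$ has index $1$. In the next three statements, $M$ is simply connected and $2n\geq8$.

\begin{prop}\label{prop:prepare}
For each sufficiently small $\epsilon>0$, there is a Hamiltonian diffeomorphism whose fixed set consists of $b(M)$ non-degenerate points and one conical point $p_i$ for each $i$ with $\Tors H_i(M)\neq0$. The links of $p_i$ are simply connected, its local homology is $\Tors H_i(M)$ concentrated in a single degree, and its label is $(\epsilon i,\,m-i/2)$. This degree and the number $m$ depend only on $n$ and the parity of $i$.
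\end{prop}

\begin{prop}\label{prop:merge}
Suppose that $\Fix(\phi)$ is finite, and that $p_0\neq p_1$ are conical fixed points whose labels differ by an element of $\cP$. There is a Hamiltonian diffeomorphism with fixed set $\Fix(\phi)\setminus\{p_1\}$, for which $p_0$ is conical with the same label as before. Each of its two links is homotopy equivalent to the wedge of the corresponding links of $p_0$ and $p_1$. The germs and labels of the other fixed points are unchanged.
\end{prop}

\begin{prop}\label{prop:resolve}
Let $p$ be a conical fixed point with simply connected links, whose local homology is a finite group $G$ in a single degree. By a modification supported near $p$, one can replace $p$ by exactly $2\gen(G)$ non-degenerate fixed points.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By Theorem \ref{thm:lower}, it suffices to find a non-degenerate Hamiltonian with $b(M)+2\tau$ orbits. The torsion of $H_*(M)$ lies in degrees $2\leq i\leq2n-3$. If $N=0$ or $2n=6$, these degrees are distinct modulo $2N$. Smale's theorem \cite{Sm} then gives a Morse function with $b(M)+2\tau$ critical points, and a small multiple of it has no other $1$-periodic orbits \cite{Yo}.

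Otherwise, since $\cP$ is not discrete, there are spheres $A$ with $c_1(A)=N$ and arbitrarily small positive area. Apply Proposition \ref{prop:prepare} with $\epsilon=\omega(A)/2N$. If two degrees differ by $2Nk$, the labels of the corresponding points differ by
\[
(2Nk\epsilon,\,-Nk)=k\,(\omega(A),-c_1(A))\in\cP .
\]
Proposition \ref{prop:merge} therefore merges all the points $p_i$ with $i\equiv j$ modulo $2N$ into a single conical point. Its links are simply connected, and its local homology is $\bigoplus_{i\equiv j}\Tors H_i(M)$, in one degree. Do this for every $j$, and apply Proposition \ref{prop:resolve} to the resulting points.
\end{proof}

\subsection{Outline of the paper}

Section \ref{sec:floer} proves Propositions \ref{prop:floer} and \ref{prop:basis}, and Section \ref{sec:example} proves Theorem \ref{thm:example}. Part \ref{part:two} is independent of these and uses no holomorphic curves. Section \ref{sec:morse} contains the Morse theory, Section \ref{sec:local} proves Propositions \ref{prop:prepare} and \ref{prop:resolve}, and Section \ref{sec:merge} proves Proposition \ref{prop:merge}.

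\part{The lower bound}

\section{Integral Floer complexes and the action filtration}\label{sec:floer}

\subsection{The quantum product}

On any closed symplectic manifold, Bai and Xu construct the complex $CF_*(H)$ over $\Lambda$, a pair-of-pants product $CF_*(H_1)\otimes CF_*(H_2)\to CF_*(H_3)$, and a PSS map from $QH_*$ to Floer homology. They prove that the maps induced on homology are independent of choices and compatible with continuation, and that the PSS map is an isomorphism \cite[Theorems A--C, E, F]{BX2}. We shift the grading so that this map has degree zero, and use it to transport the product to $QH_*$.

Suppose that some compatible almost complex structure has no non-constant holomorphic spheres. Then the classical constructions \cite{Fl,HS,PSS} apply to this structure: no bubbling occurs, and transversality is obtained by perturbing the Hamiltonian terms \cite{FHS}. In this case we use the classical theory, for which $*$ is the $\Lambda$-linear extension of the intersection product. In particular, the lower bound for $(X,\omega)$ in Theorem \ref{thm:example} will not depend on any virtual technique.

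\begin{proof}[Proof of Proposition \ref{prop:floer}]
Only the inequality remains. It is the usual triangle inequality for spectral invariants \cite{Sc,Oh}, whose proof we recall. Let $K$ be a non-degenerate Hamiltonian with $|K|\leq\delta$. The PSS map takes a Morse cycle representing $\alpha$ to a cycle in $CF_*(K)$ of action at most $O(\delta)$. The product $CF_*(K)\otimes CF_*(H)\to CF_*(H)$ can be defined by a Hamiltonian connection of curvature $O(\delta)$, and then raises action by at most $O(\delta)$. Both estimates say that certain unperturbed moduli spaces are empty, because energy is non-negative. They hold equally in \cite{BX2}, where an empty moduli space contributes zero. Thus $c(\alpha*x)\leq c(x)+O(\delta)$, and we let $\delta$ tend to $0$.
\end{proof}

\subsection{Filtered bases}

Part (2) of Proposition \ref{prop:basis} is a case of a theorem of Usher \cite{Us}. One division argument proves both parts.

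\begin{proof}[Proof of Proposition \ref{prop:basis}]
Let $\Pi_0\subset\Pi$ be the kernel of $c_1$. The capped orbits of degree $j$ and action $a$ span a free abelian group of finite rank. The parts of action $a$ of those $\xi\in P$ with $\cA(\xi)\leq a$ form a subgroup $P_a$ of it. The actions lie in finitely many cosets of $\omega(\Pi_0)$. Choose one $a$ in each coset, and lift bases of the groups $P_a$ to elements $\xi_1,\dots,\xi_k$ of $P$. For every $a$, the leading terms of those $q^A\xi_i$, with $A\in\Pi_0$, which have action $a$ form a basis of $P_a$. So the leading terms cannot cancel in a non-trivial $\Lambda_0$-linear combination of the $\xi_i$, and $k\leq\operatorname{rank}P$.

Choose $\delta>0$ so that the non-leading terms of each $\xi_i$ have action at most $\cA(\xi_i)-\delta$. Given a chain $\xi$ of action $a$ whose leading term lies in $P_a$, cancel this term by subtracting an integer combination of the $q^A\xi_i$ of action $a$, and repeat. Each step removes the top level and otherwise changes only terms which are lower by at least $\delta$. Hence the action drops by $\delta$ within finitely many steps, unless the process stops. We obtain
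\[
\xi=\sum\lambda_i\xi_i+\xi',\qquad \cA(\lambda_i\xi_i)\leq\cA(\xi),
\]
where either $\xi'=0$, or the leading term of $\xi'$ is not in $P_{\cA(\xi')}$. In both cases $\xi'$ has the least action in $\xi+P$, which proves (2). If $\xi\in P$, then $\xi'=0$, which proves (1).
\end{proof}

\section{A negatively monotone example}\label{sec:example}

\subsection{Construction of the manifold}

\begin{lem}\label{lem:Y}
There is a simply connected smooth projective fourfold $Y$ with $b_2(Y)=3$, whose canonical class $K_Y$ is ample and primitive, and whose torsion homology groups are $\bZ/2,\bZ/3,\bZ/3,\bZ/2$ in degrees $2,3,4,5$ respectively. All of $H^2(Y)$ is algebraic.
\end{lem}

\begin{proof}
By Ekedahl's theorem \cite{Ek}, there are smooth projective varieties with arbitrarily highly connected maps to $B(PGL_2(\bC)\times\bC^*)\simeq BSO(3)\times\bC\bP^\infty$. This gives a simply connected $P_1$ with $H_2(P_1)=\bZ\oplus\bZ/2$ and $H_3(P_1)=0$. Let $S\subset\bP^5$ be a smooth surface with fundamental group $\bZ/3$ \cite{Se}, and let $P_2$ be the blow-up of $\bP^5$ along $S$. Then $H_2(P_2)=\bZ^2$ and $H_3(P_2)=H_1(S)=\bZ/3$.

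The product $P_1\times P_2$ is simply connected, with $H_2=\bZ^3\oplus\bZ/2$ and $H_3=\bZ/3$, and its second cohomology is algebraic. Let $Y$ be a smooth four-dimensional complete intersection of very ample divisors in it. By adjunction, the last divisor can be chosen to make $K_Y$ ample and primitive. The Lefschetz theorem gives $\pi_1$, $H_2$ and $H_3$, and Poincar\'e duality gives $\Tors H_i(Y)\cong\Tors H_{7-i}(Y)$.
\end{proof}

Let $u$ be the hyperplane class of $\bP^2$, and let $X\subset Y\times\bP^2$ be a general hypersurface in the class $m(K_Y+u)$, where $m\equiv1\pmod{12}$ is large. Brotbek proved that a general hypersurface in a sufficiently large multiple of an ample class is Kobayashi hyperbolic \cite{Br}. So $X$ contains no rational curve, and $*$ is the intersection product.

By the Lefschetz theorem, $X$ is simply connected and $H_i(X)\cong H_i(Y\times\bP^2)$ for $i\leq4$. Together with Poincar\'e duality, this gives
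\[
\begin{array}{c|cccccc}
i&2&3&4&5&6&7\\ \hline
\Tors H_i(X)&\bZ/2&\bZ/3&\bZ/6&\bZ/6&\bZ/3&\bZ/2
\end{array}
\]
and no other torsion. The class $K_X=(m+1)K_Y+(m-3)u$ is ample, and $N=\gcd(m+1,m-3)=2$. Modulo $4$, the torsion is $\bZ/6$ in each degree, so $\tau=4$. We let $\omega$ be a K\"ahler form in the class $K_X=-c_1$.

\subsection{Computation of the bound}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $\pi\colon X\to Y$ be the projection, and $\pi^!\colon H_i(Y)\to H_{i+2}(X)$ its Gysin map. The general fibre is a plane curve of degree $m$, so $\pi_*(u\cap\pi^!a)=ma$. Since $m$ is prime to $6$, Lemma \ref{lem:Y} shows that
\begin{equation}\label{eq:cap}
u\cap\ \colon\Tors H_i(X)\to\Tors H_{i-2}(X)\quad\text{is non-zero for } i=4,5,6,7 .
\end{equation}
This operation is multiplication by the Poincar\'e dual of $u$.

Here $\Lambda=\bZ[q,q^{-1}]$, with $\deg q=4$ and $\nu(q)=2$, and each group $T_j$ is cyclic of order $6$. An admissible system has at least one element in each degree modulo $4$. Suppose that it has only two elements of even degree. After multiplying them by powers of $q$ and adjusting their weights, we may take them to be generators $x\in T_4$ and $x'\in T_6$, with weights $w$ and $w'$. By \eqref{eq:cap}, the class $u\cap x'$ is a non-zero multiple of $x$, so $w\leq w'$. Likewise $u\cap x$ is a non-zero multiple of $q^{-1}x'$, so $w'+2\leq w$. This is a contradiction. The same argument applies to generators of $T_5$ and $T_7$. So there are at least three elements of each parity, and $\ell\geq6$.

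Theorem \ref{thm:lower} now gives $\Arn(X,\omega)\geq b(X)+12$. Smale's theorem provides a Morse function with exactly $b(X)+12$ critical points, so equality holds and $\ell=6$. Finally, $H^2(X;\bR)$ has dimension $4$ and consists of $(1,1)$-classes. Hence there are K\"ahler forms arbitrarily close to $\omega$ whose periods are not discrete, and Theorem \ref{thm:sharp} applies to them.
\end{proof}

\begin{rem}\label{rem:eight}
The manifold $Y$ has real dimension $8$, with $N=1$ and $\tau=2$. For a generic K\"ahler form, Theorem \ref{thm:sharp} gives a non-degenerate Hamiltonian with $b(Y)+4$ orbits, whereas every Morse function on $Y$ has at least $b(Y)+8$ critical points.
\end{rem}

\part{Hamiltonians with the minimal number of orbits}\label{part:two}

\section{Morse theory and conical critical points}\label{sec:morse}

\subsection{Filling a ball}

Let $B$ be a compact manifold with smooth boundary, and $F$ a function defined near $\partial B$. We say that $F$ is \emph{outward} along $\partial B$ if $0$ is a regular value of $F|_{\partial B}$ and, at each critical point of $F|_{\partial B}$, the outward derivative of $F$ is non-zero and has the sign of $F$. We then put $\partial_\pm B=\partial B\cap\{\pm F\geq0\}$.

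It suffices for this that, at each point of $\partial B$, we have $dF\neq0$ and some outward pointing vector $R$ makes $RF$ a positive multiple of $F$. Conversely, if $F$ is outward, a partition of unity gives an outward pointing vector field with $RF=F$. Its flow is a collar in which $F=e^t\,F|_{\partial B}$.

A \emph{triad} is a cobordism between manifolds with boundary which is a product along its side. Morse functions on a triad are required to be constant on the two ends, to be the projection to the interval on the side, and to have no critical point on the boundary. If such a function is negative on the lower end and positive on the upper end, it becomes outward when the corners are rounded. Every splitting $\partial B=\partial_-B\cup\partial_+B$ as above arises in this way from a triad.

\begin{lem}\label{lem:fill}
Let $F$ be outward along the boundary of a ball $B$ of dimension $d\geq6$, with $\partial_\pm B$ non-empty. There is a function $\tilde F$ on $B$, equal to $F$ near $\partial B$, with either of the following properties.
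\begin{enumerate}
\item It has a single critical point, at a prescribed interior point. In prescribed coordinates there, it is a cone whose links are diffeomorphic to $\partial_\pm B$.
\item It is a Morse function with $2\gen(G)$ critical points. Here we assume that $\partial_\pm B$ are simply connected, and that $H_*(B,\partial_-B)$ is a finite group $G$ in a single degree.
\end{enumerate}
\end{lem}

\begin{proof}
We first find a function $F'$ on $B$ which has the required critical points, and is outward with the same sets $\partial_\pm B$. For (1), identify $B$ with the unit ball so that a disc about a zero of $F|_{\partial B}$ becomes a neighbourhood of the hemisphere $s\geq0$, with $F$ having the sign of $y$ there. Then take a cone with the same signs as $F$ on the sphere. The disc theorem lets us move its vertex and coordinates as prescribed, after reflecting the coordinate $x$ if necessary.

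For (2), we use Smale's theorem \cite{Sm}: a simply connected triad of dimension at least $6$ with simply connected ends has a Morse function with the least number of critical points allowed by its relative homology. The side plays no role, since the handle moves in the proof \cite[\S\S6--8]{Mi} take place away from it.

After matching collars, we have $F=e^th$ and $F'=e^th'$ for $-1\leq t\leq0$, with $h=\mu h'$ for a smooth function $\mu>0$. For small $\epsilon>0$, there is a positive function $\lambda$ on the collar with $\partial_t\lambda>0$, equal to $\epsilon e^t$ near $t=-1$ and to $\mu e^t$ near $t=0$. The function $\lambda h'$ has no critical point, and we extend it by $\epsilon F'$.
\end{proof}

\subsection{Splitting off a quadratic form}

For $2\leq i\leq2n-3$, write $i=i'+2k$ with $i'\in\{2,3\}$. Then $0\leq k\leq n-3$. On $\bC^{n-3}$, put
\[
Q_i(z)=-\pi\sum_{j\leq k}|z_j|^2+\pi\sum_{j>k}|z_j|^2 ,
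\]
and write $z=(z_-,z_+)$ for the negative and positive variables.

\begin{lem}\label{lem:split}
Let $W$ be a cobordism of dimension $2n\geq8$ between closed simply connected manifolds. Let $f\colon W\to[-1,1]$ be a Morse function, equal to $\pm1$ on $\partial_\pm W$, whose critical points have indices $i$ and $i+1$, both of which occur. Then there is a function on $W$, equal to $f$ near $\partial W$, with a single critical point, near which it is
\[
C(v)+Q_i(z),\qquad (v,z)\in\bR^6\times\bC^{n-3}.
\]
Here $C$ is a cone with local homology $H_{*+2k}(W,\partial_-W)$. Its link $L_-$ is simply connected if $i$ is odd, and its link $L_+$ is simply connected if $i$ is even.
\end{lem}

\begin{proof}
Place the critical points $a$ of index $i$ at level $-1/2$, and the critical points $b$ of index $i+1$ at level $1/2$. Choose a gradient-like field $Z$ which is linear with eigenvalues $\pm1$ in Morse charts. Split each chart so that $f$ is the sum of a constant, a quadratic form in $v\in\bR^6$ of index $i'$ or $i'+1$, and $Q_i(z)$. We say that an invariant submanifold with framed normal bundle is \emph{hyperbolic} if the linearised flow on the normal bundle is $(z_-,z_+)\mapsto(e^{-t}z_-,e^tz_+)$ in the framing. The subspaces $\{z=0\}$ of the charts are hyperbolic. A framed submanifold of $\Sigma=f^{-1}(0)$ generates a hyperbolic submanifold, by transporting and rescaling its frames. We shall find a hyperbolic $6$-ball which contains all the trajectories joining critical points.

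\smallskip
\emph{Step 1: a framed plumbing.}
The level $\Sigma$ contains the belt spheres $S_a$, of dimension $2n-1-i$, and the attaching spheres $S_b$, of dimension $i$. We make the two families transverse, and use finger moves to make their union connected. The subspaces $\{z=0\}$ trace out framed submanifolds
\[
T_a\cong S^{5-i'}\times D^{i'},\qquad T_b\cong D^{5-i'}\times S^{i'}
\]
of $\Sigma$, whose cores lie in $S_a$ and $S_b$.

At each point $e\in S_a\cap S_b$, choose coordinates $(p,z_-,q,z_+)$ on $\Sigma$, with $p\in\bR^{i'}$ and $q\in\bR^{5-i'}$, in which $S_a=\{p=z_-=0\}$ and $S_b=\{q=z_+=0\}$. Near each point of the core of $T_a$, there are coordinates in which $S_a$ has this same form and $T_a$ is $\{z=0\}$, with its standard framing. By reflecting a coordinate of $p$ or of $q$, we can give these coordinates either orientation along $S_a$ and normal to it. Since $S_a$ is connected and of dimension at least $2$, an isotopy of $\Sigma$ preserving $S_a$ carries such charts to the chosen charts at all the points $e\in S_a$. We realise this isotopy by changing $Z$ just below $\Sigma$, in a region where we keep $Zf$ constant \cite[Lemma 4.7]{Mi}. We treat $T_b$ in the same way, just above $\Sigma$.

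Now $T_a$ and $T_b$ agree as framed manifolds near each $e$. A thin regular neighbourhood of the cores in the union of all the $T_a$ and $T_b$ is therefore a connected framed $5$-manifold $U_0$. The cores are simply connected, so $\pi_1U_0$ is the fundamental group of the graph $\Theta$ formed by the critical points and the trajectories joining them.

\smallskip
\emph{Step 2: a hyperbolic ball.}
The complement of the $S_a$ in $\Sigma$ is diffeomorphic to the complement in $\partial_-W$ of spheres of codimension $2n-i\geq3$, so it is simply connected. The same holds for the complement of the $S_b$. At least one of the two families has codimension at least $3$ in $\Sigma$, so the complement of both families is simply connected as well.

Represent a basis of the free group $\pi_1U_0$ by disjoint circles in $\partial U_0$. As $\dim\Sigma\geq7$, they bound disjoint embedded discs which avoid all the spheres and leave $U_0$ in the outward direction. After shrinking $U_0$ towards the cores, we may assume that the discs meet $U_0$ only along their boundaries. Along each circle, the framing of $U_0$ is a $(2n-6)$-frame in the normal bundle of the disc, which has rank $2n-3$. It extends over the disc, because $O(2n-3)/O(3)$ is simply connected. The complementary bundle thickens the disc to a framed $2$-handle. Let $U$ be the union of $U_0$ with these handles.

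Let $V$ be the closure of the union of the trajectories through $U$, intersected with $\{|f|\leq3/4\}$. Near the critical points, $V$ is $\{z=0\}$. So $V$ is a $6$-dimensional triad, which lies in a slightly larger hyperbolic submanifold $V^+$ without boundary. The function $g=f|_V$ has critical points of indices $i'$ and $i'+1$. It has the same connecting trajectories as $f$, and the framing makes their signs agree. Hence $H_*(V,\partial_-V)=H_{*+2k}(W,\partial_-W)$.

The part of $V$ generated by $U_0$ is a regular neighbourhood of $\Theta$, and $V$ is obtained from it by attaching $2$-handles along a basis of $\pi_1\Theta$. Thus $V$ is contractible, and has a decomposition into handles of index at most $2$. Its boundary is then simply connected, so $V$ is a ball after rounding corners \cite[\S9]{Mi}. If $i'=3$, then $V$ is built on $\partial_-V$ with handles of index at least $3$, so $\partial_-V$ is simply connected. If $i'=2$, the same holds for $\partial_+V$. By Lemma \ref{lem:fill}(1), there is a function $\tilde g$ on $V^+$ which equals $f$ outside a compact subset of the interior of $V$, and whose only critical point is a cone with links $\partial_\pm V$.

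\smallskip
\emph{Step 3: extension to $W$.}
Choose tubular coordinates $(v,z)$ about $V^+$ which induce the framing. By hyperbolicity, $ZQ_i=2\pi|z|^2+O(|z|^3)$. So there is a small open neighbourhood $O$ of $V$ on whose closure $ZQ_i\geq|z|^2$, and $Z(\tilde g(v))>0$ wherever $v$ is not in the interior of $V$. By continuity, the last inequality also holds for $v$ near $\partial V$.

Since $V$ contains $\Theta$, every point $w\notin V$ has a half-trajectory which reaches $\partial W$ without meeting $V$. In a thin flow tube about this half-trajectory, multiply a transverse bump function by a monotone step function. This gives a function $\beta_w$ which vanishes near $V$, with $Z\beta_w\geq0$ everywhere and $Z\beta_w>0$ at $w$. Let $\theta(t)$ vanish for $|t|\leq4/5$, have positive derivative elsewhere, and equal $t$ near $\pm1$. Add to $\theta(f)$ small multiples of finitely many $\beta_w$, cut off near $\partial W$. We obtain a function $F_0$ with $ZF_0\geq0$, which equals $f$ near $\partial W$, vanishes on an open neighbourhood $O'\subset O$ of $V$, and satisfies $ZF_0>0$ outside $O$.

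Put $F_1=\epsilon'\tilde g(v)+Q_i(z)$. At points of $O\setminus O'$ with $v\in V$, the norm $|z|$ is bounded below. Hence $ZF_1>0$ on $O\setminus O'$ when $\epsilon'$ is small. Let $\chi$ be supported in the tubular neighbourhood and equal to $1$ on $O$. For small $\epsilon$, the function $F_0+\epsilon\chi F_1$ has positive derivative along $Z$ outside $O'$, and it equals $\epsilon F_1$ on $O'$. After rescaling $z$, it has the required form.
\end{proof}

\begin{cor}\label{cor:function}
Let $M$ be simply connected, with $2n\geq8$. There is a function $f$ on $M$ with $b(M)$ non-degenerate critical points, and one further critical point $p_i$ for each $i$ with $\Tors H_i(M)\neq0$. In Darboux coordinates at $p_i$,
\[
f=i+C(v)+Q_i(z),
\]
where $C$ is as in Lemma \ref{lem:split}, with local homology $\Tors H_i(M)$ in degree $i'$.
\end{cor}

\begin{proof}
Take Smale's minimal Morse function, ordered by index. By the basis theorem \cite[Theorem 7.6]{Mi}, its complex may be taken to be a direct sum of $b(M)$ copies of $\bZ$ and of two-term complexes, with those in degrees $(i,i+1)$ presenting $\Tors H_i(M)$. Critical points of equal index can be reordered freely. So we may arrange that these two-term complexes account for exactly the critical points in $W_i=f^{-1}[i-\frac14,i+\frac14]$.

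There are no critical points of index $1$ or $2n-1$, so both sides of a regular level are simply connected. One of the two sides is built on that level with handles of index at least $3$. The level is therefore simply connected, and Lemma \ref{lem:split} applies to each $W_i$. Finally, by the disc theorem, composing $f$ with a diffeomorphism of $M$ turns the coordinates $(v,z)$ into Darboux coordinates, after reflecting a coordinate of $v$ if necessary.
\end{proof}

\subsection{Signpost: the role of the splitting}

The points $p_i$ carry their torsion in different degrees, and no function can combine them. A Hamiltonian diffeomorphism, however, does not distinguish a small negative rotation of a plane from a negative rotation by almost a full turn, after the latter is read as a small positive one: the two are joined through rotations with no fixed vector. We next use this in the planes $z_j$ to bring all the torsion of a given parity into one degree. The Maslov index in the label records the shift.

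\section{Local modifications of Hamiltonian diffeomorphisms}\label{sec:local}

\subsection{Replacing a local Hamiltonian}\label{sec:replace}

Suppose that $\phi=\phi_F$ on an open subset $O$ of a Darboux chart. Let $F'-F$ be supported in a compact set $E$ such that
\[
\hat E=\bigcup_{|t|\leq1}\phi_F^t(E)
\]
lies in $O$. This holds, for instance, if $E$ is a small neighbourhood of a compact set of critical points of $F$. The isotopy $\psi_t=\phi_{F'}^t\phi_F^{-t}$ is generated by $(F'-F)\circ\phi_{F'}^{-t}$, and is supported in $\bigcup_{0\leq t\leq1}\phi_F^t(E)$. We append it to the isotopy of $\phi$, and say that $\psi_1\phi$ is obtained by \emph{replacing $F$ with $F'$}.

The new map is $\phi_{F'}$ on $O$, and $\phi$ elsewhere. A fixed point can be gained or lost only if its trajectory meets $E$, and such a trajectory stays in $\hat E$ for unit time. At a common critical point $p$ of $F$ and $F'$, the isotopy $\psi_t$ is stationary, and the integral of its Hamiltonian is $F'(p)-F(p)$.

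We shall use the fact that a $1$-periodic orbit in $\bR^{2n}$, along which the Hessian of the Hamiltonian has norm less than $2\pi$, is constant. This follows from Wirtinger's inequality applied to the velocity (cf.\ \cite{Yo}).

Write $w=(s,u)\in\bR\times\bR^{2n-1}$. Let $I$ be either the origin or the segment $[0,1]\times\{0\}$, and put respectively
\[
\rho_\delta=|w|^2/\delta^2,\qquad
\rho_\delta=|u|^2/\delta^2+\vartheta(-s/\delta)+\vartheta((s-1)/\delta).
\]
Here $\vartheta\geq0$ is a fixed smooth convex function which vanishes exactly on $(-\infty,0]$. The set $B=\{\rho_\delta\leq1\}$ is a ball.

\begin{lem}\label{lem:refill}
There is a constant $\eta_0>0$ with the following property. Suppose that $\phi=\phi_F$ near $I$, that $F$ and $dF$ vanish on $I$, and that the Hessian of $F$ has norm at most $\eta_0$ on $I$. Suppose that $F$ is outward along the positive levels of the functions $\rho_\delta$ near $I$. Let $\delta$ be small, and let $\tilde F$ be any function on $B$ which equals $F$ near $\partial B$. For small $\epsilon>0$, we can replace $F$ near $I$ with a function equal to $\epsilon\tilde F$ on $B$, so that the fixed set $I$ is replaced by exactly the critical set of $\tilde F$.
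\end{lem}

\begin{proof}
Let $\chi$ be non-decreasing, equal to $0$ near $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $m=\epsilon+(1-\epsilon)\chi(\rho_\delta)$, and let $F'$ be $\epsilon\tilde F$ on $B$ and $mF$ outside $B$. At a critical point of $mF$, the form $dF$ would be a non-positive multiple of $F\,d\rho_\delta$, which is impossible because $F$ is outward.

On $\{\rho_\delta\leq2\}$, and for small $\delta$, Taylor's theorem gives $|F|=O(\eta_0\delta^2)$ and $|dF|=O(\eta_0\delta)$. The first two derivatives of $m$ are $O(\delta^{-1})$ and $O(\delta^{-2})$. The Hessian of $mF$ is therefore $O(\eta_0)$, with a constant independent of $F$, $\delta$ and $\epsilon$. Choosing $\eta_0$ small, then $\delta$, and then $\epsilon$, makes the Hessian of $F'$ smaller than $2\pi$ near $I$. So the $1$-periodic orbits of $F'$ there are its critical points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:resolve}]
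A cone is outward along every sphere about its vertex, and its Hessian vanishes there. Apply Lemma \ref{lem:refill} to the function $\tilde F$ of Lemma \ref{lem:fill}(2). For small $\epsilon$, the non-degenerate critical points of $\epsilon\tilde F$ are non-degenerate fixed points.
\end{proof}

\subsection{Rotating the normal planes}

\begin{proof}[Proof of Proposition \ref{prop:prepare}]
Let $f$ be as in Corollary \ref{cor:function}. For small $\epsilon$, the fixed points of $\phi_{\epsilon f}$ are the critical points of $f$ \cite{Yo}, and the Morse critical points are non-degenerate fixed points. Near $p_i$, put $r_j=\pi|z_j|^2$ and $r=\sum r_j$, so that
\[
\epsilon f=\epsilon i+\epsilon C(v)+\sum\epsilon_jr_j,\qquad |\epsilon_j|=\epsilon .
\]
In what follows, the upper sign is used when $i$ is odd, and the lower sign when $i$ is even. Let $m_j$ be the integer for which $\theta_j=m_j\pm\epsilon$ lies in the same component of $\bR\setminus\bZ$ as $\epsilon_j$. Explicitly, $m_j=0$ if $\epsilon_j=\pm\epsilon$, and $m_j=\mp1$ otherwise. Hence
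\begin{equation}\label{eq:maslov}
\sum m_j=\begin{cases}-k=\frac32-\frac i2&\text{if $i$ is odd,}\\[2pt] n-3-k=n-2-\frac i2&\text{if $i$ is even.}\end{cases}
\end{equation}

Choose cutoff functions $\chi(v)$ and $\mu(r)$ with values in $[0,1]$, which have small supports and equal $1$ near $0$. Taking $\mu$ to be a slowly varying function of $\log r$, we arrange that $|r\mu'(r)|<\epsilon$. Replace $\epsilon f$ with
\[
F'=\epsilon f+\chi(v)\mu(r)\sum(\theta_j-\epsilon_j)r_j .
\]
The flow of $F'$ preserves each $r_j$, and rotates $z_j$ at the rate of $\partial F'/\partial r_j$ turns per unit time. This rate is at distance less than $\epsilon$ from the interval between $\epsilon_j$ and $\theta_j$, so it stays in a single component of $\bR\setminus\bZ$. A point with $z\neq0$ is therefore not fixed. On $\{z=0\}$ the flow is unchanged. Thus the fixed set is unchanged.

Rotations by whole turns are trivial, so near $p_i$ the new diffeomorphism is $\phi_F$, where
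\[
F=\epsilon C(v)\pm\epsilon\pi|z|^2 .
\]
The vector field $R=\big(\frac{|v|^2}{|v|^2+2}\,v,\ \frac12z\big)$ satisfies $RF=F$, so $F$ is outward along the boundary of every small round ball $B$.

We determine $\partial_\pm B$ for the upper sign; the other case is symmetric. The flow of $R$ allows us to replace $B$ by a product $D^6\times D^{2n-6}$ whose first factor is much smaller than the second. There $\{F<0\}$ retracts onto $\{C<0\}$, while $\{F>0\}$ is homotopy equivalent to
\[
\big(\{C>0\}\times D^{2n-6}\big)\cup\big(D^6\times S^{2n-7}\big).
\]
So $\partial_-B\simeq L_-$, and $\partial_+B$ is homotopy equivalent to the join $L_+*S^{2n-7}$. The first is simply connected by Lemma \ref{lem:split}, and the second because $L_+$ is non-empty and $2n-7\geq1$. For the lower sign, $\partial_+B\simeq L_+$ and $\partial_-B\simeq L_-*S^{2n-7}$. The group $H_*(B,\partial_-B)$ is thus $\Tors H_i(M)$, in degree $3$ if $i$ is odd and in degree $2n-4$ if $i$ is even.

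For $2\pi\epsilon\leq\eta_0$, Lemmas \ref{lem:refill} and \ref{lem:fill}(1) turn $p_i$ into a conical fixed point with links $\partial_\pm B$. Neither replacement changes the value of the Hamiltonian at $p_i$, so the first component of the label is $\epsilon i$. The linearised isotopy at $p_i$ is homotopic to a rotation of each plane $z_j$ by $\theta_j$ turns, followed by a rotation by $\mp\epsilon$ turns. Its Maslov index is therefore given by \eqref{eq:maslov}.
\end{proof}

\section{Merging conical fixed points}\label{sec:merge}

We prove Proposition \ref{prop:merge} by embedding a model in $M$, in which the two points can be joined by a segment of fixed points.

\subsection{The model}

Let $I=[0,1]\times\{0\}$, and recall that $w=(s,u)$, so that $x$ and $y$ are among the coordinates of $u$. Centre the chart of $p_0$ at the left end of $I$. Centre the chart of $p_1$ at the right end, after composing it with $(s,\sigma)\mapsto(-s,-\sigma)$. On the half-spaces which contain $I$, the two cones are
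\[
c_0\,y\,e^{-1/(s^2+|u|^2)}\qquad\text{and}\qquad c_1\,y\,e^{-1/((1-s)^2+|u|^2)},
\]
with $c_0,c_1>0$. A partition of unity in $s$ joins them to a function $F$ on $\bR^{2n}$, which equals the first cone for $s\leq1/3$ and the second for $s\geq2/3$. In the slab $0\leq s\leq1$, it has the form
\[
F=y\,\mu(s,|u|^2),
\]
where $\mu$ is non-decreasing in its second variable, and is positive except at the ends of $I$. On the part of the $(s,x)$-plane in the slab, the flow of $F$ fixes $s$ and satisfies $\dot x=\mu(s,x^2)$. Hence
\[
K=\bigcup_{0\leq t\leq1}\phi_F^t(I)
\]
is an isotropic disc with two cusps, bounded by $I$ and $\phi_F(I)$, and $K\cap\phi_F^{-1}(K)=I$.

\subsection{Embedding the model}

We use the relative form of Gromov's $h$-principle for subcritical isotropic immersions \cite[\S3.4.2]{Gr}, \cite{EM}. Let $\Delta$ be a closed $2$-disc, and let $j\colon\Delta\to M$ satisfy $\int j^*\omega=0$. Let $J\colon T\Delta\to j^*TM$ be an injective bundle map with isotropic image, which equals $dj$ near $\partial\Delta$. If $2n\geq6$, then $(j,J)$ is homotopic through such pairs, relative to a neighbourhood of $\partial\Delta$, to a pair $(j',dj')$.

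\begin{lem}\label{lem:embed}
After a perturbation of $\phi$ which is supported away from $\Fix(\phi)$ and does not change this set, there is a symplectic embedding $\iota$ of a neighbourhood of $K$ into $M$ with the following properties.
\begin{enumerate}
\item It agrees with the two charts near the ends of $I$, and $\phi\iota=\iota\phi_F$ near $I$.
\item The only fixed points in $\iota(K)$ are $p_0$ and $p_1$.
\item $\iota(K)\cap\phi^{-1}(\iota(K))=\iota(I)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an embedded arc $\gamma$ from $p_0$ to $p_1$, which agrees with $I$ in the charts near its ends and contains no other fixed point. By general position, we may assume that $\gamma$ meets $\phi(\gamma)$ only at its ends. The neighbourhood theorem for isotropic arcs extends the charts to a symplectic embedding $\iota$ of a neighbourhood of $I$, with $\iota(I)=\gamma$. Near $\phi_F(I)$, define $\iota=\phi\iota\phi_F^{-1}$. The two definitions agree near the ends. So $\iota$ is a symplectic embedding near $\partial K$, and it satisfies (1).

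A map $j\colon K\to M$ which agrees with $\iota$ near $\partial K$ has two invariants. The first is its area. The second is the Maslov index of the trivialisation $d\iota$ along $\partial K$, with respect to a symplectic trivialisation of $j^*TM$. Consider the class of $j$ given by the strip $\phi_t(\gamma(s))$. By Stokes' theorem, its area is, up to sign, the difference of the integrals of $H_t$ at $p_1$ and $p_0$. The strip carries the trivialisation $d\phi_t\circ d\iota\circ(d\phi_F^t)^{-1}$. This equals $d\iota$ for $t=0,1$, and restricts to the loops $d\phi_t(p_0)$ and $d\phi_t(p_1)$ on the two sides. With suitable signs, the two invariants of this class therefore form the difference of the labels.

Adding a sphere $A$ to $j$ changes this pair by $\pm(\omega(A),-c_1(A))$. The relative sign of the two entries is universal, and can be read from the full rotation of $S^2$. Its time-one map is the identity, and the labels of its minimum and maximum are $(0,1)$ and $(\omega(S^2),-1)$. Since the labels of $p_0$ and $p_1$ differ by an element of $\cP$, we can choose $j$ to have zero area, and so that $d\iota$ extends to a symplectic trivialisation $J$ of $j^*TM$.

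Apply the $h$-principle to $J|_{TK}$, on a smooth disc in the interior of $K$ whose complement in $K$ lies in the region where $j=\iota$. The homotopy lifts to the full trivialisation. We may thus assume that $j$ is an isotropic immersion, with $J|_{TK}=dj$. Weinstein's neighbourhood theorem, relative to $\partial K$, then extends $\iota$ to a symplectic immersion of a neighbourhood of $K$. Precompose it with a small generic Hamiltonian diffeomorphism supported away from $\partial K$. Since $2+2<2n$, it becomes injective on $K$, and satisfies (2). It is then an embedding near $K$.

By (1) and the equality $K\cap\phi_F^{-1}(K)=I$, property (3) holds near $I$. The set of points of $\iota(K\setminus I)$ which $\phi$ maps into $\iota(K)$ is therefore compact, and it is disjoint from $\iota(I)\cup\Fix(\phi)$. Precompose $\phi$ with a small generic Hamiltonian diffeomorphism supported near this set. As $2+2<2n$, the set disappears. No fixed point is created, because the perturbation is small and its support is a compact set without fixed points.
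\end{proof}

\subsection{A segment of fixed points}

\begin{proof}[Proof of Proposition \ref{prop:merge}]
Let $\kappa\colon[0,\infty)\to[0,1]$ be smooth and non-decreasing, vanishing only at $0$ and equal to $1$ on $[1,\infty)$. For small $\eta>0$, put
\[
F^\sharp=y\,\mu(s,|u|^2)\,\kappa\Big(\frac{|u|^2}{\eta^2s^2(1-s)^2}\Big)\qquad\text{for }0<s<1,
\]
and $F^\sharp=F$ elsewhere. The difference $F^\sharp-F$ is supported in
\[
E=\{0\leq s\leq1,\ |u|\leq\eta s(1-s)\}.
\]
It is smooth at the ends of $I$, since $F$ is flat there and the derivatives of the last factor grow only polynomially. The function $F^\sharp$ and its first two derivatives vanish on $I$. In the slab, $F^\sharp$ is $y$ times a non-decreasing function of $|u|^2$ which is positive off $I$. Hence
\begin{equation}\label{eq:monotone}
\dot x=\partial_yF^\sharp>0\qquad\text{on }\{0\leq s\leq1\}\setminus I .
\end{equation}

For small $\eta$, the set $\hat E=\bigcup_{|t|\leq1}\phi_F^t(E)$ lies in the slab. Away from the ends of $I$, this follows by continuity, since $s$ is constant on the trajectories through $I$. Near the left end, flatness gives $|\nabla F|\leq|w|/10$. So a point $w\in E$ moves by at most $|w|/5$ in unit time, which is less than its coordinate $s$ unless $w=0$. The right end is similar. A $1$-periodic orbit of $F^\sharp$ which meets $E$ stays in $\hat E$, so by \eqref{eq:monotone} it is a point of $I$.

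As $\eta$ tends to $0$, the support of $\psi_t=\phi_{F^\sharp}^t\phi_F^{-t}$ shrinks into any given neighbourhood of $K$. We may thus use $\iota$ to regard $\psi_t$ as a Hamiltonian isotopy of $M$, and set $\phi'=\psi_1\phi$. Near $\iota(I)$, we have $\phi'=\phi_{F^\sharp}$. Let $p$ be fixed by $\phi'$ but not by $\phi$. Then both $p$ and $\phi(p)$ lie in the support of $\psi_1$. For small $\eta$, Lemma \ref{lem:embed}(3) forces $p$ into the neighbourhood of $\iota(I)$ on which $\phi=\phi_F$, and hence $\phi'=\phi_{F^\sharp}$. Its $F^\sharp$-orbit must meet $E$, so $p\in\iota(I)$. Together with Lemma \ref{lem:embed}(2), this gives
\[
\Fix(\phi')=\Fix(\phi)\cup\iota(I).
\]

It remains to contract the segment. Let $R(w)$ be the vector from the nearest point of $I$ to $w$. Off $I$, we have $dF^\sharp\neq0$ and $R\rho_\delta>0$, and $RF^\sharp$ is a positive multiple of $F^\sharp$. So $F^\sharp$ is outward along the levels of $\rho_\delta$. On the boundary of $B=\{\rho_\delta\leq1\}$, it has the sign of $y$ within the slab, and the signs of the two cones on the two caps. Each of $\partial_\pm B$ is therefore a boundary connected sum of the corresponding links of $p_0$ and $p_1$, and is homotopy equivalent to their wedge.

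Lemmas \ref{lem:refill} and \ref{lem:fill}(1) now replace the fixed set $\iota(I)$ with a single conical fixed point at $p_0$, whose links are $\partial_\pm B$. All the Hamiltonians which we appended vanish at $p_0$ together with their first two derivatives, so its label is unchanged. They vanish identically near the other fixed points.
\end{proof}

\end{document}
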